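\documentclass[leqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nrm}[1]{|\!|\!|#1|\!|\!|}

\title{Stokes Flows in Arbitrary Perforated Domains:\\
a universal inf-sup theorem and a nearly linear solver}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
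We study the Stokes system outside an arbitrary closed set of obstacles, with no
hypothesis of periodicity, regularity, connectivity or scale separation. We prove
that the natural norm of the pressure is equivalent to the norm given by a scalar
Darcy problem with an explicit permeability. The constants depend only on the
dimension. This determines, up to such constants, the inf-sup constant of every
bounded open set and the permeability of every periodic medium. It also shows
that smooth compactly supported solenoidal fields are dense among the solenoidal
fields of $H^1_0$ on every bounded open set. For the standard discretization on
$N$ voxels we obtain a preconditioner that is uniform over all geometries, and a
randomized solver that reaches accuracy $\epsilon$ in
$O(N\log^3N\log(1/\epsilon))$ operations.
\end{abstract}

\section{Introduction}

Let $B\subset\R^d$, $d\ge2$, be a closed set, which comprises the obstacles and
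the exterior of the container. In the fluid domain $\Omega=\R^d\setminus B$, the
velocity $u$ and the pressure $p$ solve
\begin{equation}\label{stokes}
-\Delta u+\nabla p=f,\qquad \Div u=0,\qquad u\in H^1_0(\Omega)^d .
\end{equation}
The practical question is whether this problem can be solved at a low and
guaranteed cost when $B$ is very complicated.

Jankowiak and Lozinski \cite{JL} approach it with a Crouzeix--Raviart multiscale
finite element method (MsFEM), which they analyze for smooth, isolated,
$\eps$-periodic obstacles. Two inequalities underlie their analysis: a Poincar\'e
inequality and an inf-sup inequality \cite[Lemma 3.3]{JL}, both with constants of
order $\eps$. Together they express that the medium behaves like a Darcy medium
of permeability $\eps^2$. A real pore space has throats of all widths, dead ends,
almost closed cavities and clouds of small grains. It has no single scale $\eps$,
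and its inf-sup constant can be arbitrarily small.

We show here what replaces these inequalities for an arbitrary $B$. We define a
length $\rho(x)$, roughly the distance from $x$ at which the obstacles first have
a significant capacity, and prove that
\begin{equation}\label{intro}
\sup_{v\in C_c^\infty(\Omega)^d}
\frac{\big(\int_\Omega p\Div v\big)^2}{\int_\Omega|\nabla v|^2}
\ \simeq\ \inf_q\int_\Omega|p-q|^2+\rho^2|\nabla q|^2 ,
\end{equation}
with constants that depend only on $d$. In this sense every Stokes flow obeys
Darcy's law with local permeability $\rho^2$. On a voxel image, $\rho$ is computed
in linear time, and \eqref{intro} reduces the Stokes system to a bounded number
of scalar diffusion problems per digit of accuracy. The fast Laplacian solvers of
\cite{ST,KS} then solve the fully resolved problem in nearly linear time. To our
knowledge no such bound was known for all geometries. Classical nested dissection
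costs $O(N^2)$ operations in three dimensions, and the usual bounds for iterative
methods involve the inf-sup constant.

We briefly recall related work. The method of \cite{JL} was extended to high-order
weights in \cite{FAO}. A localized multiscale method for Stokes problems with
bounded coefficients is analyzed in \cite{HL}, and periodic homogenization
estimates under weak regularity are proved in \cite{Loz}. Pressure norms of sum
type, and the associated preconditioners, come from the time-dependent Stokes
problem \cite{CC,MW}. They have been adapted to channel-dominated domains
\cite{MBF}, to slender domains \cite{SKKM} and to periodic arrays of pillars
\cite{Xin}. These are the closest predecessors of \eqref{intro}, and each treats a
particular class of geometries. The classical inf-sup condition holds on John
domains \cite{ADM}. On simply connected planar domains, and under additional
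hypotheses in higher dimension, it is equivalent to a Poincar\'e inequality
weighted by the distance to the boundary \cite{JKK}. Corollary \ref{cor:beta}
gives a criterion for all bounded open sets. General upper bounds for the
permeability in terms of scalar problems are given in \cite{Tor,AT}; Corollary
\ref{cor:perm} is a two-sided bound. Finally, Heywood \cite{Hey} showed that
uniqueness for \eqref{stokes} depends on the density of smooth solenoidal fields,
which can fail in unbounded domains. In bounded domains this density is known
under regularity assumptions \cite[Section III.4]{Galdi} and for certain classes
of planar sets \cite{Sve,DW}. As far as we know the general case was open. It is
settled in Corollary \ref{cor:dense}.

Section \ref{sec:main} defines $\rho$ and states the results. Section
\ref{sec:local} contains the central estimate, which controls the pressure among
obstacles of small capacity. Section \ref{sec:tech} gives two technical lemmas on
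$\rho$. The main theorem and its corollaries are proved in Section
\ref{sec:proof}, and the discrete problem is treated in Section \ref{sec:discrete}.

\section{A Darcy norm for the pressure}\label{sec:main}

The letters $c,C$ denote positive constants that depend only on $d$, and
$a\simeq b$ means $ca\le b\le Ca$. We write $|v|_{H^1}=\|\nabla v\|_{L^2}$. Our
only hypothesis is qualitative.

\begin{assumption}\label{ass}
$\Omega$ is a nonempty open set, and $\|v\|_{L^2}\le C_\Omega|v|_{H^1}$ on
$H^1_0(\Omega)$ for some $C_\Omega<\infty$.
\end{assumption}

Every nonempty open set of finite measure satisfies it. The value of $C_\Omega$
enters none of our estimates.

\subsection{The local permeability}
Cubes have sides parallel to the axes. The side of $Q$ is $\ell(Q)$, the closed
concentric cube of side $\lambda\ell(Q)$ is $\lambda Q$, and $\av g_Q$ is the mean
of $g$ on $Q$. The dyadic cubes are the sets $2^{-k}(j+[0,1)^d)$, with $k\in\Z$
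and $j\in\Z^d$. The \emph{neighbors} of a dyadic cube $Q$ are the $3^d$ dyadic
cubes of the same side in $3Q$, including $Q$.

For a dyadic cube $Q$, define $\vartheta(Q)\in[0,1)$ by
\begin{equation}\label{vartheta}
\frac1{\vartheta(Q)}=\inf_\mu\sum_{P\subset Q\text{ dyadic}}
\Big(\frac{\ell(Q)}{\ell(P)}\Big)^{d-2}\mu(P)^2 ,
\end{equation}
where $\mu$ runs over the probability measures on $B\cap Q$. This is a normalized
capacity of $B\cap Q$ (Lemma \ref{lem:tree}). It equals $0$ if $Q\subset\Omega$
and $3/4$ if $Q\subset B$, and it satisfies
\begin{equation}\label{rec}
\vartheta(Q)=\frac{s}{1+s},\qquad s=2^{2-d}\sum_{P\text{ child of }Q}\vartheta(P).
\end{equation}
Let $\delta=\delta(d)\in(0,2^{-d}]$ be a small constant, fixed in Section
\ref{sec:proof}. A dyadic cube is \emph{blocked} if one of its neighbors $P$ has
$\vartheta(P)\ge\delta$. For $x\in\Omega$ we set
\begin{equation}\label{rho}
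\rho(x)=\text{side of the smallest blocked cube containing }x .
\end{equation}
Clearly $\rho\ge\frac12\dist_\infty(\cdot,B)$, and we shall see that $\rho$ is
bounded.

\begin{remark}
For the obstacles of \cite{JL}, $\rho$ is comparable to the distance to $B$. In
general it is much larger. For an $\eps$-periodic array of balls of radius
$a\ll\eps$ in $\R^3$, the recursion \eqref{rec} gives $\rho^2\simeq\eps^3/a$ away
from the balls. This is the familiar permeability of a dilute array.
\end{remark}

\subsection{The main result}
For $p\in L^2_{loc}(\Omega)$ define two seminorms, possibly infinite:
\[
\|\nabla p\|_{-1}=\sup_{v\in C_c^\infty(\Omega)^d}\frac{\int_\Omega p\Div v}{|v|_{H^1}},
\qquad
\nrm p^2=\inf_{q\in H^1_{loc}(\Omega)}\int_\Omega|p-q|^2+\rho^2|\nabla q|^2 .
\]

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, every $p\in L^2_{loc}(\Omega)$ satisfies
\[
c\,\nrm p\le\|\nabla p\|_{-1}\le C\,\nrm p ,
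\]
where $c$ and $C$ depend only on the dimension.
\end{theorem}

Let $L^2_0(\Omega)$ be the space of square integrable functions of mean zero.

\begin{corollary}\label{cor:beta}
Let $|\Omega|<\infty$, and set
\[
\beta=\inf_{p\in L^2_0(\Omega)}\frac{\|\nabla p\|_{-1}}{\|p\|_{L^2}},\qquad
\lambda=\inf_{q\in L^2_0(\Omega)\cap H^1_{loc}(\Omega)}
\frac{\int_\Omega\rho^2|\nabla q|^2}{\int_\Omega q^2}.
\]
Then $\beta^2\simeq\lambda/(1+\lambda)$. In particular, $\Div$ maps
$H^1_0(\Omega)^d$ onto $L^2_0(\Omega)$ if and only if $\lambda>0$.
\end{corollary}

By \cite[Lemma 2.7]{JL}, the Crouzeix--Raviart MsFEM is inf-sup stable with this
same constant $\beta$.

\begin{corollary}\label{cor:dense}
Let $|\Omega|<\infty$. Every $v\in H^1_0(\Omega)^d$ with $\Div v=0$ is the limit in
$H^1$ of divergence free fields of class $C_c^\infty(\Omega)^d$. For every
$f\in H^{-1}(\Omega)^d$, problem \eqref{stokes} has a solution with
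$p\in L^2_{loc}(\Omega)$, the pair $(u,\nabla p)$ is unique, and
$|u|_{H^1}+\nrm p\simeq\sup_v\langle f,v\rangle/|v|_{H^1}$.
\end{corollary}

Suppose next that $B$ is $\Z^d$-periodic and that Assumption \ref{ass} holds. Let
$Y=[0,1)^d\cap\Omega$, and let $X$ be the $H^1$ closure of the smooth periodic
fields that vanish near $B$. The permeability tensor $K$ is defined by
\begin{equation}\label{K}
K\xi\cdot\xi=\max\Big\{\int_Y2\,\xi\cdot v-|\nabla v|^2\ :\ v\in X,\ \Div v=0\Big\}.
\end{equation}

\begin{corollary}\label{cor:perm}
For all $\xi\in\R^d$ we have
$K\xi\cdot\xi\simeq\inf_q\int_Y\rho^2|\xi-\nabla q|^2$, where $q$ runs over the
periodic functions in $H^1_{loc}(\Omega)$.
\end{corollary}

\subsection{Voxel case}
The dyadic cubes of a given side $h<1$ are called voxels. Each of the $N=h^{-d}$
voxels of $[0,1)^d$ is declared fluid or solid in an arbitrary way, and all other
voxels are solid. Let $B$ be the closure of the union of the solid voxels. A face
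is \emph{open} if it separates two fluid voxels.

We use the marker-and-cell scheme. A discrete pressure has one value $p_V$ on each
fluid voxel $V$. A discrete velocity has one normal component $v_F$ on each face
$F$, with $v_F=0$ unless $F$ is open. Its divergence $\Div_hv$ on a voxel is the
outgoing flux divided by $h^d$. Define matrices $\mathsf A$ and $\mathsf B$ by
\[
v^T\mathsf Av=|v|_h^2=h^{d-2}\sum_F\sum_{i=1}^d(v_{F+he_i}-v_F)^2,\qquad
p^T\mathsf Bv=\int_\Omega p\Div_hv .
\]
The discrete Stokes problem and its Schur complement are
\begin{equation}\label{mac}
\mathsf Au-\mathsf B^Tp=f,\quad \mathsf Bu=0;\qquad\qquad
\mathsf S=\mathsf B\mathsf A^{-1}\mathsf B^T .
\end{equation}
Let $\rho_V$ be the side of the smallest blocked cube containing $V$. For an open
face $F=V|V'$, let $\rho_F=\min(\rho_V,\rho_{V'})$. The two-point Darcy matrix
$\mathsf L$ and the discrete pressure seminorm are given by
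\[
q^T\mathsf Lq=h^{d-2}\sum_{F=V|V'\text{ open}}\rho_F^2(q_V-q_{V'})^2,\qquad
\nrm p_h^2=\min_q\big(\|p-q\|_{L^2}^2+q^T\mathsf Lq\big).
\]
The matrices $\mathsf S$ and $\mathsf L$ have the same kernel, the pressures that
are constant on each component of $\Omega$. Let $\mathsf L^+$ be the
pseudo-inverse of $\mathsf L$.

\begin{theorem}\label{thm:discrete}
For every $h$ and every choice of the fluid voxels, the following holds.

{\rm(i)} $p^T\mathsf Sp\simeq\nrm p_h^2$ for all $p$. Equivalently, the
eigenvalues of $(h^{-d}I+\mathsf L^+)\,\mathsf S$ on $(\ker\mathsf L)^\perp$ lie
in $[c,C]$.

{\rm(ii)} Given $f$ and $\epsilon\in(0,\frac12)$, a randomized algorithm computes,
with high probability, an approximation $(\tilde u,\tilde p)$ of the solution of
\eqref{mac} such that
\[
|u-\tilde u|_h+\nrm{p-\tilde p}_h\le\epsilon\,\big(|u|_h+\nrm p_h\big).
\]
Its expected number of arithmetic operations is at most
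$CN\log^3N\log(1/\epsilon)$.
\end{theorem}

Operations are counted in exact arithmetic. We have not tried to obtain realistic
values of $\delta$, $c$ and $C$, and we report no numerical experiments.

\section{The pressure among obstacles of small capacity}\label{sec:local}

Throughout this section $d\ge3$.

\subsection{Capacity and medians}
We use standard facts of potential theory \cite{Lan}. Let $G(x)=c_d|x|^{2-d}$ be
the fundamental solution of $-\Delta$. The capacity $\capa(A)$ of a bounded Borel
set is the minimum of $\int|\nabla\phi|^2$ over the $\phi\in\dot H^1(\R^d)$ with
$\phi\ge1$ quasi-everywhere (q.e.) on $A$. It is subadditive, and continuous along
decreasing sequences of compact sets. The minimizer is the superharmonic function
$U_A=G*\mu_A$, where $\mu_A\ge0$ is carried by $\bar A$ and has mass $\capa(A)$.
It increases with $A$, satisfies $0\le U_A\le1$, and equals $1$ q.e.\ on $A$.
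Moreover $\int\nabla U_A\cdot\nabla\phi=0$ if $\phi=0$ q.e.\ on $A$. For $s>0$ the
set $\{U_A>s\}$ is bounded and open, with capacity at most $s^{-2}\capa(A)$.

Let a Borel set $E$ play the role of the obstacles. For any cube $Q$ put
\[
\theta(Q)=\ell(Q)^{2-d}\capa(E\cap5Q),\qquad U_Q=U_{E\cap5Q}.
\]
The formula $U_A=G*\mu_A$ gives, with some $c_0=c_0(d)>0$,
\begin{equation}\label{basic}
\theta(Q)\le C,\qquad U_Q\ge c_0\theta(Q)\ \text{ on }5Q,\qquad
\av{U_Q}_{5Q}\le C\theta(Q).
\end{equation}
We call $Q$ \emph{permeable} if $\theta(Q)<\delta_0$. The small constant
$\delta_0=\delta_0(d)$ is subject to two conditions. The first is that
\begin{equation}\label{half}
|Q\cap\{U_Q\le\tfrac12\}|\ge\tfrac12|Q|\quad\text{for every permeable }Q,
\end{equation}
which can be ensured by \eqref{basic}. The second is \eqref{rows} below.

For a measurable $p:\R^d\to\R$, let $m(Q)$ be its smallest median on $Q$. For
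$b\in\R$ and $\lambda\ge0$,
\begin{equation}\label{median}
|Q\cap\{|p-b|>\lambda\}|<\tfrac12|Q|\quad\Longrightarrow\quad|m(Q)-b|\le\lambda .
\end{equation}
Put $\gamma=2^{-d-3}$ and define the oscillation
\[
\omega(Q)=\min\big\{\lambda\ge0:\ |3Q\cap\{|p-m(Q)|>\lambda\}|\le\gamma|Q|\big\}.
\]
By \eqref{median}, $\omega(Q)\le2\lambda$ as soon as
$|3Q\cap\{|p-b|>\lambda\}|\le\gamma|Q|$ for some $b$.

\subsection{A maximal estimate}
Let $R$ be any cube. Its \emph{subcubes} are $R$ and the cubes obtained from it by
repeated bisection. For $x\in R$, let $\mathcal C(x)$ be the set of subcubes
$Q\ni x$ such that $Q$ and all smaller subcubes containing $x$ are permeable. Put
\[
\mathcal M_R(x)=\sup_{Q\in\mathcal C(x)}\big(|p(x)-m(Q)|+\omega(Q)\big),
\]
with the value $0$ if $\mathcal C(x)$ is empty.

\begin{theorem}\label{thm:local}
Let $E$ be closed, and let $p:\R^d\to\R$ be measurable with
$p\in L^2_{loc}(\R^d\setminus E)$. Assume that $\nabla p=\Div D$ in
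$\R^d\setminus E$, where $D\in L^2_{loc}(\R^d)^{d\times d}$. Then, for every cube $R$,
\[
\|\mathcal M_R\|_{L^2(R)}\le C\|D\|_{L^2(4R)} .
\]
\end{theorem}

The difficulty is that cutting off a test field near $E$ creates a divergence,
which is paired with the pressure in a region where the pressure is unknown. We
shall assume a bound there and show that it implies a better one. This use of an
unknown best constant is inspired by Tolsa's induction for analytic capacity
\cite{Tol}. The gain comes from Lemma \ref{lem:wake}.

The first lemma is a form of Wiener's classical estimate.

\begin{lemma}\label{lem:wiener}
Let $Q$ be a subcube of $R$, and let $x\in4Q$ satisfy $U_Q(x)\le\frac12$. Then
$\sum\theta(P)\le C$, where the sum is over the subcubes $P$ of $R$ with $x\in4P$
and $\ell(P)\le\ell(Q)$.
\end{lemma}

\begin{proof}
There are at most $5^d$ such cubes of each size. Fix a large integer $n=n(d)$.
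Discard the $n$ largest sizes and split the remaining cubes into $5^dn$ families.
It then suffices to treat a sequence $P_1,P_2,\dots$ with
$\ell(P_{j+1})\le2^{-n}\ell(P_j)$ for $j\ge0$, where $P_0=Q$.

Let $a_j$ be the infimum of $U_Q$ in the interior of $5P_j$. Write
$U=U_{P_{j+1}}$ and $b=\frac12c_0\theta(P_{j+1})$. For $n$ large,
$5P_{j+1}\subset\frac92P_j$, and $U\le C2^{-n(d-2)}\theta(P_{j+1})\le b$ outside
$\frac92P_j$. Hence
\[
w=\big((1-a_j)(U-b)-(U_Q-a_j)\big)_+\one_{5P_j}
\]
belongs to $H^1(\R^d)$, and it vanishes q.e.\ on $E\cap5P_{j+1}$. Therefore
$\int\nabla U\cdot\nabla w=0$, while $\int\nabla U_Q\cdot\nabla w\ge0$. This gives
$\int|\nabla w|^2\le0$, so $w=0$. Since $U\ge2b$ on $5P_{j+1}$, we obtain
$1-a_{j+1}\le(1-a_j)(1-b)$. Thus
$\frac12\le1-U_Q(x)\le\exp\big(-\frac12c_0\sum_{j\ge1}\theta(P_j)\big)$.
\end{proof}

The next lemma sums oscillations over the scales, by means of Lerner's median
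decomposition \cite{Ler}. We denote by $M$ the uncentered Hardy--Littlewood maximal
operator over cubes.

\begin{lemma}\label{lem:sum}
Let $E$ be Borel, $p$ measurable, and $F,W\ge0$. Suppose that every permeable
subcube $Q$ of $R$ satisfies
\[
\omega(Q)\le\inf_QF+\alpha(Q),\qquad
\alpha(Q)^2=\frac{\theta(Q)}{|Q|}\int_{4Q\cap\{U_Q\le1/2\}}W^2 .
\]
Then $\|\mathcal M_R\|_{L^2(R)}\le C\|F\|_{L^2(R)}+C\|W\|_{L^2(4R)}$.
\end{lemma}

\begin{proof}
For each $x$, apply Lemma \ref{lem:wiener} to a largest subcube $Q$ with $x\in4Q$
and $U_Q(x)\le\frac12$. This gives
\begin{equation}\label{alpha}
\sum_Q\alpha(Q)^2|Q|\le C\|W\|_{L^2(4R)}^2 .
\end{equation}

Call a permeable subcube $T$ a \emph{top} if $T=R$ or if its parent is not
permeable. The \emph{tree} of $T$ consists of the permeable subcubes $Q\subset T$
such that all the cubes between $Q$ and $T$ are permeable. Each permeable subcube
belongs to exactly one tree, and each $\mathcal C(x)$ lies in a single tree.

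We select a family $\mathcal S$ of cubes, starting with all the tops. When $S$ has
been selected, let $X_S=S\cap\{|p-m(S)|>\omega(S)\}$, and consider the maximal
subcubes $Q\subset S$ with $|Q\cap X_S|>2\gamma|Q|$. Their total measure is at most
$|S|/2$. We select those that belong to the same tree as $S$, and repeat. If
$Q\subset S$ is not strictly contained in one of these maximal cubes, then
$|Q\cap X_S|\le2^{d+1}\gamma|Q|=|Q|/4$, so that $|m(Q)-m(S)|\le\omega(S)$.
Consequently $|m(Q)-m(T)|\le\sum_{S\in\mathcal S}\omega(S)\one_S(x)$ whenever
$Q\ni x$ is in the tree of $T$. For almost every $x$, $m(Q)\to p(x)$ as $Q$ shrinks
to $x$. Hence
\begin{equation}\label{pointwise}
\mathcal M_R\le2\sum_{S\in\mathcal S}\omega(S)\one_S+F+\sup_Q\alpha(Q)\one_Q
\quad\text{a.e.\ in }R .
\end{equation}

We claim that $\sum_{S\in\mathcal S,\,S\subset Q}|S|\le C|Q|$ for every subcube $Q$.
Within one tree the measures decay geometrically. The sum is therefore at most
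$2|Q|+2\sum|T|$, the last sum being over the tops $T\subset Q$. The sets
$Z_T=T\cap\{U_T\le\frac12\}$ have measure at least $|T|/2$ by \eqref{half}. If
$x\in Z_T$, the smaller tops containing $x$ have distinct parents, which lie in $T$
and are not permeable. By Lemma \ref{lem:wiener} there are at most $C/\delta_0$ of
them. So the sets $Z_T$ have bounded overlap, and the claim follows.

Applied to the maximal subcubes in each level set, the claim gives
$\sum_{\mathcal S}|S|\inf_Sg\le C\int_Rg$ for all $g\ge0$. In particular
$\sum_{\mathcal S}|S|\av g_S^2\le C\int(Mg)^2\le C\int g^2$. By duality,
\[
\Big\|\sum_{\mathcal S}\omega(S)\one_S\Big\|_{L^2}^2\le C\sum_{\mathcal S}\omega(S)^2|S|
\le C\|F\|_{L^2(R)}^2+C\sum_Q\alpha(Q)^2|Q| .
\]
We conclude with \eqref{alpha} and \eqref{pointwise}.
\end{proof}

We now construct solenoidal fields that are uniformly close to a constant on an
arbitrary open set, with an energy controlled by its capacity. The idea is to give
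the set a long wake.

\begin{lemma}\label{lem:wake}
Let $O$ be bounded and open, $0<\eta<1$ and $1\le i\le d$. There is a divergence
free field $z_i\in\dot H^1(\R^d)^d$ such that $|z_i|\le2$ a.e.,
$|z_i-e_i|\le\eta$ a.e.\ on $O$, and
\[
\|\nabla z_i\|_{L^2}^2\le C_\eta\capa(O),\qquad
\|z_i\|_{L^{d/(d-1)}(Q)}\le C_\eta\capa(O)\quad\text{for every unit cube }Q .
\]
Here and below, $C_\eta$ depends only on $d$ and $\eta$.
\end{lemma}

\begin{proof}
Take $i=1$ and write $x=(x_1,x')$. For $a\ge2$ let $Jx=(x_1/a,x')$,
$G_a=G\circ J$ and $U=U_{JO}\circ J$. Then $0\le U\le1$ and $U=1$ on $O$. Moreover
$U=G_a*\nu$ for a measure $\nu\ge0$. Both the mass of $\nu$ and
$\|\nabla U\|^2_{L^2}$ are at most $C(a,d)\capa(O)$.

The function
\[
\Psi(x)=\int_{x_1/a}^{x_1}G(s,x')\,ds
\]
is smooth for $x\ne0$ and homogeneous of degree $3-d$. Since $G$ is harmonic,
\[
\Delta\Psi(x)=(1-a^{-2})(\partial_1G)(Jx)=\frac{a^2-1}{a}\,\partial_1G_a(x).
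\]
This holds in the sense of distributions on $\R^d$, because
$\nabla\Psi$ and $G_a$ are $O(|x|^{2-d})$. Furthermore, with $C$ independent of $a$,
\[
|\partial_1\Psi|=|G-a^{-1}G_a|\le G_a,\qquad
|\nabla_{x'}\Psi|\le C\int_{|x_1|/a}^\infty(s+|x'|)^{1-d}ds\le CG_a .
\]
Therefore the field
\[
z_1=Ue_1-\frac a{a^2-1}\,\nabla\Psi*\nu
\]
is divergence free and satisfies $|z_1-Ue_1|\le CU/a$. Choose $a$ with
$C/a\le\eta$. This gives the pointwise bounds. The $L^{d/(d-1)}$ bound follows from
$|z_1|\le2G_a*\nu$ and Minkowski's inequality. Finally, $z_1-Ue_1$ is a gradient
and lies in $L^{2d/(d-2)}$. So $z_1$ is the Leray projection of $Ue_1$, and
$\|\nabla z_1\|_{L^2}\le\|\nabla U\|_{L^2}$.
\end{proof}

We can now set up the induction. A triple $(E,p,D)$ is \emph{admissible} if $E$ is
Borel, $p$ and $D$ belong to $L^2_{loc}(\R^d)$, and
\begin{equation}\label{adm}
\int p\Div v=\int D:\nabla v
\end{equation}
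for every compactly supported $v\in H^1(\R^d)^d$ that vanishes q.e.\ on $E$.
Enlarging $E$ preserves admissibility. Put $t=c_0\delta_0/2$. For
$\Lambda,\kappa\ge0$, let $H(\Lambda,\kappa)$ be the following statement:
\emph{for every admissible triple and every cube $Q$,}
\begin{equation}\label{H}
\min_{b\in\R}\|p-b\|_{L^2(Q\cap\{U_Q\le t\})}\le\|W\|_{L^2(4Q)},\qquad
W^2=\Lambda^2|D|^2+\kappa^2p^2 .
\end{equation}
The statement $H(0,1)$ is trivially true. Replacing $p$ and $D$ by zero on $E$
changes neither \eqref{adm} nor the left side of \eqref{H}. Hence
$H(\Lambda,\kappa)$ implies \eqref{H} with $4Q\setminus E$ in place of $4Q$.

In the next two lemmas we assume $H(\Lambda,\kappa)$, take $\eta\in(0,1)$, and
write
\[
W_\eta=C_\eta|D|+C\eta W .
\]
The constants in $W_\eta$ may increase from line to line. They never depend on
$\Lambda$ or $\kappa$, and $C$ does not depend on $\eta$. We also set
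$\gamma'=3^{-d}\gamma/4$.

\begin{lemma}\label{lem:tiny}
There is $\delta_1=\delta_1(d,\eta)>0$ with the following property. Let $(E,p,D)$
be admissible, and let $P$ be a cube of side $s$ with
$\capa(E\cap15P)\le\delta_1s^{d-2}$. Then there are $b_P\in\R$ and $\lambda_P\ge0$
such that $|3P\cap\{|p-b_P|>\lambda_P\}|\le\gamma'|P|$ and
\[
s^{d-1}\lambda_P\le Cs^{d/3-1}\|D\|_{L^{3/2}(3P)}
+\capa(E\cap15P)^{1/2}\,\|W_\eta\|_{L^2(12P\setminus E)} .
\]
\end{lemma}

\begin{proof}
By scaling, assume that $Q=3P$ is a unit cube. Write $\theta=\theta(Q)$, $U=U_Q$
and $w=\|W\|_{L^2(4Q\setminus E)}$, and let $b$ be given by \eqref{H}. Define
\[
\zeta=\min\{1,(2-2U/t)_+\},\qquad\tilde p=\zeta(p-b),\qquad O=\{U>t/2\}.
\]
Then $\|\tilde p\|_{L^2(Q)}\le w$ and
$\|\nabla\zeta\|_{L^2}^2+\capa(O)+|O\cap Q|\le C\theta$. Also $\nabla\zeta=0$
a.e.\ outside $O\cap\{U\le t\}$.

Choose $g$ on $Q$ with mean zero, $|g|\le2$ and
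$\int_Q\tilde pg=\|\tilde p-\av{\tilde p}_Q\|_{L^1(Q)}$. Bogovskii's operator
\cite[Section III.3]{Galdi} gives $\phi$ with $\Div\phi=g$ and
$\|\phi\|_{W^{1,r}_0(Q)}\le C(r,d)$ for all $1<r<\infty$. In particular
$|\phi|\le C$. Extend $\phi$ by zero. With the fields of Lemma \ref{lem:wake}, set
\[
\psi=\sum_i\phi_i\,(e_i-z_i),\qquad v=\zeta\psi .
\]
Then $|\psi|\le C$ a.e., and $|\psi|\le C\eta$ a.e.\ on $O$. The field $v$ belongs
to $H^1$ and vanishes outside $Q$ and on the open set $\{U>t\}$. It is thus allowed
in \eqref{adm}. Since $\Div z_i=0$ and $\int\Div v=0$, we get
\begin{equation}\label{three}
\int_Q\tilde p\,g=\sum_i\int_Q\tilde p\,\nabla\phi_i\cdot z_i
-\int_Q(p-b)\,\psi\cdot\nabla\zeta+\int_QD:\nabla v .
\end{equation}
We bound the three terms in turn.
\begin{itemize}
\item Let $\sigma=1+\frac d{d-1}>2$. By H\"older's inequality and $|z_i|\le2$,
\[
\big\||\nabla\phi|\,|z_i|\big\|_{L^2(Q)}\le C\|z_i\|_{L^\sigma(Q)}
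\le C_\eta\theta^{d/(2d-1)} .
\]
The exponent exceeds $\frac12$, so this is at most $\eta\sqrt\theta$ if $\delta_1$
is small. The first term is then bounded by $C\eta\sqrt\theta\,w$.
\item The second term is bounded by
$C\eta\,w\,\|\nabla\zeta\|_{L^2}\le C\eta\sqrt\theta\,w$.
\item The difference
$\nabla v-\zeta\nabla\phi=\psi\otimes\nabla\zeta
-\zeta\sum_i(z_i\otimes\nabla\phi_i+\phi_i\nabla z_i)$
vanishes a.e.\ on $E$, and its $L^2$ norm is at most $C_\eta\sqrt\theta$. So the
third term is bounded by
$C\|D\|_{L^{3/2}(Q)}+C_\eta\sqrt\theta\,\|D\|_{L^2(Q\setminus E)}$.
\end{itemize}
Thus
\[
\|\tilde p-\av{\tilde p}_Q\|_{L^1(Q)}\le C\|D\|_{L^{3/2}(Q)}
+\sqrt\theta\,\|W_\eta\|_{L^2(4Q\setminus E)} .
\]
Outside $O$ we have $\tilde p=p-b$, and $|O\cap Q|\le\gamma'|P|/2$ if $\delta_1$ is
small. Chebyshev's inequality gives the result with $b_P=b+\av{\tilde p}_Q$.
\end{proof}

The threshold $\delta_1$ depends on $\eta$. To close the induction we must return
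to the fixed threshold $\delta_0$ without losing the factor $\eta$. This is
possible because a set of small capacity misses most lines.

\begin{lemma}\label{lem:osc}
For every admissible triple and every permeable cube $Q$,
\begin{equation}\label{osc}
\omega(Q)\le C_\eta\av{|D|^{3/2}}_{4Q}^{2/3}
+\Big(\frac{\theta(Q)}{|Q|}\Big)^{1/2}\|W_\eta\|_{L^2(4Q\cap\{U_Q\le1/2\})} .
\end{equation}
\end{lemma}

\begin{proof}
Assume $\ell(Q)=1$. Adding the set $\{U_Q>\frac12\}$ to $E$ multiplies $\theta(Q)$
by at most $4$. So it suffices to prove \eqref{osc} with the last norm taken over
$4Q\setminus E$, under the hypothesis $\theta=\theta(Q)<4\delta_0$.

Write $U=U_Q=G*\mu$. Divide $3Q$ into cubes $P$ of side $s=s(d,\eta)$, where $1/s$
is an integer and $s\le\min(\delta_1,1/30)$. There is $c_1=c_1(d)>0$ such that
\begin{equation}\label{localcap}
\capa(E\cap15P)\le4\mu(30P)\quad\text{if }U\le c_1\text{ at some point of }P .
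\end{equation}
To see this, write $U=U'+U''$, where $U'$ is the potential of $\mu|_{30P}$.
Comparing kernels gives $U''\le Cc_1\le\frac12$ on $15P$. Hence $2U'\ge1$ q.e.\ on
$E\cap15P$, and $\int|\nabla U'|^2=\int_{30P}U'\,d\mu\le\mu(30P)$.

Call $P$ \emph{bad} if $U>c_1$ on all of $P$ or if $4\mu(30P)>\delta_1s^{d-2}$.
Lemma \ref{lem:tiny} applies to the other cubes, which we call \emph{good}. The
cubes $30P$ lie in $4Q$ and have bounded overlap. By \eqref{localcap} and the
Cauchy--Schwarz inequality,
\begin{equation}\label{Sigma}
\Sigma:=\sum_{P\text{ good}}s^{d-1}\lambda_P
\le C_\eta\|D\|_{L^{3/2}(4Q)}+C\sqrt\theta\,\|W_\eta\|_{L^2(4Q\setminus E)} .
\end{equation}

In each coordinate direction the cubes $P$ form $(3/s)^{d-1}$ rows. There are at
most $C\theta s^{2-d}/\delta_1\le C\theta s^{1-d}$ bad cubes of the second kind. If
a row contains a bad cube of the first kind, integration along lines shows that the
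integral of $U+|\nabla U|$ over this row is at least $c_1s^{d-1}$. Since
$\|U\|_{W^{1,1}(3Q)}\le C\sqrt\theta$, there are at most $C\sqrt\theta\,s^{1-d}$
such rows. The proportion of rows containing a bad cube is therefore at most
$C_1\sqrt{\delta_0}$, where $C_1$ depends neither on $\delta_0$ nor on $\eta$. We
require that
\begin{equation}\label{rows}
dC_1\sqrt{\delta_0}\le\gamma' .
\end{equation}

Pick $x,y\in3Q$ independently and uniformly, and join them by changing one
coordinate at a time. The path lies in $d$ rows, each uniformly distributed among
the rows of its direction. The sum of $\lambda_P$ over the good cubes of these rows
has expectation at most $d\Sigma$. Hence each of the following four events has
probability at most $\gamma'$:
\begin{itemize}
\item one of the $d$ rows contains a bad cube;
\item the sum just described exceeds $d\Sigma/\gamma'$;
\item the cube $P\ni x$ is good and $|p(x)-b_P|>\lambda_P$;
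\item the cube $P\ni y$ is good and $|p(y)-b_P|>\lambda_P$.
\end{itemize}
Adjacent good cubes satisfy $|b_P-b_{P'}|\le\lambda_P+\lambda_{P'}$, because their
exceptional sets cannot cover $P$. So $|p(x)-p(y)|\le C\Sigma$ with probability at
least $1-3^{-d}\gamma$. By Fubini's theorem there is $y$ with
$|3Q\cap\{|p-p(y)|>C\Sigma\}|\le\gamma$. Thus $\omega(Q)\le2C\Sigma$, and
\eqref{Sigma} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Assume $H(\Lambda,\kappa)$, and take an admissible triple and a cube $R$. By Lemma
\ref{lem:osc}, we may apply Lemma \ref{lem:sum} to $W_\eta$ and
$F=C_\eta\big(M(|D|^{3/2}\one_{4R})\big)^{2/3}$. Since $M$ is bounded on $L^{4/3}$,
\[
\|\mathcal M_R\|_{L^2(R)}^2\le\int_{4R}C_\eta|D|^2+C\eta^2W^2 .
\]
Fix $\eta=\eta(d)$ such that $C\eta^2\le\frac12$.

Let $x\in R$ satisfy $U_R(x)\le t$. Every subcube $Q\ni x$ has
$c_0\theta(Q)\le U_Q(x)\le U_R(x)\le t$, so it is permeable. Thus
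$R\in\mathcal C(x)$ and $|p(x)-m(R)|\le\mathcal M_R(x)$. We have proved that
\[
H(\Lambda,\kappa)\ \Longrightarrow\ H(\Lambda',\kappa'),\qquad
\Lambda'^2=C+\tfrac12\Lambda^2,\quad\kappa'^2=\tfrac12\kappa^2 .
\]
Iterate from $H(0,1)$. Admissible pressures are locally square integrable, so in
the limit we obtain $H(C,0)$. Consequently \eqref{osc} holds for all admissible
triples, with $C|D|$ in place of $W_\eta$.

Now let $(E,p,D)$ be as in the theorem. Put $E_n=\{\dist(\cdot,E)\le1/n\}$. Let
$p_n=0$ on $E_n\cap\{|p|>n\}$ and $p_n=p$ elsewhere. The triples $(E_n,p_n,D)$ are
admissible, and $p_n\to p$ pointwise. Let $Q$ be permeable for $E$. With obvious
notation, $\theta_n(Q)\to\theta(Q)$ and $U_{Q,n}\ge U_Q$. So $Q$ is permeable for
$E_n$ when $n$ is large, and $\lambda=\limsup\omega_n(Q)$ is bounded by the right
side of \eqref{osc} for $E$. The medians $m_n(Q)$ are bounded, so a subsequence
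converges to some $b$. Fatou's lemma gives
$|3Q\cap\{|p-b|>\lambda\}|\le\gamma|Q|$, whence $\omega(Q)\le2\lambda$. A last
application of Lemma \ref{lem:sum} proves the theorem.
\end{proof}

\section{Technical lemmas}\label{sec:tech}

We return to $d\ge2$ and to the closed set $B$.

\subsection{Dyadic capacity}
The comparison of tree capacities with Euclidean ones is well known \cite{PP}. We
recall what we need.

\begin{lemma}\label{lem:tree}
{\rm(i)} The recursion \eqref{rec} holds.

{\rm(ii)} If $d\ge3$, then $\vartheta(Q)\simeq\ell(Q)^{2-d}\capa(B\cap Q)$.

{\rm(iii)} If $d=2$, the value of $\vartheta$ on a dyadic cube $Q\times I$, for the
obstacle $B\times\R$, equals $\vartheta(Q)$.
\end{lemma}

\begin{proof}
(i) If the children $P$ of $Q$ receive the masses $a_P$, the infimum in
\eqref{vartheta} is $1+2^{d-2}\sum a_P^2/\vartheta(P)$. Its minimum under the
constraint $\sum a_P=1$ is $1+1/s$.

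(ii) The number $1/\capa(B\cap Q)$ is the infimum of $\iint G(x-y)\,d\mu\,d\mu$
over the same measures. This energy is comparable to
$\sum_{P\subset Q}\ell(P)^{2-d}\mu(P)^2$. Indeed, on the one hand
$\sum_{P\ni x,y}\ell(P)^{2-d}\le C|x-y|^{2-d}$. On the other hand, for each dyadic
length $r\le\ell(Q)$,
$(\mu\otimes\mu)\{|x-y|_\infty\le r\}\le3^d\sum_{\ell(P)=r}\mu(P)^2$.

(iii) Fix the projection $\mu$ of the measure on $Q$. By the Cauchy--Schwarz
inequality, the sum in \eqref{vartheta} is smallest for the product of $\mu$ with
the uniform measure on $I$. It then equals the planar sum for $\mu$.
\end{proof}

\subsection{A Hardy inequality on perforated domains}
The next lemma replaces the Poincar\'e inequality with constant $\eps$. Capacitary
radii were used by Maz'ya and Shubin \cite{MS} to estimate the first Dirichlet
eigenvalue, and a Hardy inequality with a capacitary distance appears among
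Maz'ya's problems \cite{Maz}. We believe that a proof has recently been announced,
and we claim no priority for this lemma.

\begin{lemma}\label{lem:hardy}
$\|v/\rho\|_{L^2(\Omega)}\le C\delta^{-1}|v|_{H^1}$ for all $v\in H^1_0(\Omega)$.
\end{lemma}

\begin{proof}
Let $v\in C_c^\infty(\Omega)$ and $g=|\nabla v|$. Call a dyadic cube
\emph{principal} if, for some $j\in\Z$, it is maximal among the dyadic cubes with
$\av g_S>2^j$. Put $a(S)=\ell(S)\av g_S$ for principal cubes, and $a(S)=0$
otherwise. Then
\begin{equation}\label{principal}
\sum_S\ell(S)^{d-2}a(S)^2\le\sum_j4^{j+d}\,|\{Mg>2^j\}|\le C\|g\|_{L^2}^2 .
\end{equation}
Define
\[
\tau(P)=\inf_{y\in B\cap P}\ \sum_{S:\ y\in S\subset P}a(S),
\]
with $\tau(P)=0$ if $B\cap P$ is empty.

Given $x\in\Omega$, choose a dyadic $P$ with $\ell(P)=\rho(x)$, $x\in3P$ and
$\vartheta(P)\ge\delta$. For $y\in B\cap P$ we have $v(y)=0$, so Poincar\'e's
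inequality and telescoping give
\[
|v(x)|\le C\ell(P)Mg(x)+C\sum_{P':\ y\in P'\subset P}\ell(P')\av g_{P'} .
\]
Each $P'$ with $\av g_{P'}>0$ lies in a principal cube $S$ with
$\av g_{P'}\le2\av g_S$. Either $S\subset P$, or $S\supset P$ and then
$\av g_S\le3^dMg(x)$. Summing geometric series, we find
$|v(x)|\le C\rho(x)Mg(x)+C\tau(P)$. Hence
\begin{equation}\label{hardy1}
\int_\Omega\frac{v^2}{\rho^2}\le C\|g\|_{L^2}^2
+C\delta^{-2}\sum_P\vartheta(P)^2\ell(P)^{d-2}\tau(P)^2 .
\end{equation}

Put $e(Q)=\vartheta(Q)\ell(Q)^{d-2}\tau(Q)^2$. Suppose $\vartheta=\vartheta(Q)>0$,
and let $\tau'$ be the minimum of $\tau$ over the children of $Q$ that meet $B$.
Then $\tau(Q)=a(Q)+\tau'$, so that
$\tau(Q)^2\le\tau'^2/(1-\vartheta/2)+2a(Q)^2/\vartheta$. By \eqref{rec}, the sum of
$\vartheta(P)\ell(P)^{d-2}$ over the children equals
$\vartheta\,\ell(Q)^{d-2}/(1-\vartheta)$. Since
$(1+\vartheta/2)(1-\vartheta)\le1-\vartheta/2$, we obtain
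\[
\Big(1+\frac{\vartheta(Q)}2\Big)e(Q)\le\sum_{P\text{ child of }Q}e(P)
+3\ell(Q)^{d-2}a(Q)^2 .
\]
This is trivial if $\vartheta(Q)=0$. Sum it over the cubes of side at most $L$.
Only finitely many have $e(Q)\ne0$, since such cubes meet both $B$ and $\supp v$.
Letting $L\to\infty$ gives $\sum\vartheta(Q)e(Q)\le6\sum\ell(Q)^{d-2}a(Q)^2$. With
\eqref{principal} and \eqref{hardy1}, this proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The upper bound follows from Lemma \ref{lem:hardy} and the identity
\begin{equation}\label{parts}
\int_\Omega p\Div v=\int_\Omega(p-q)\Div v-\int_\Omega\nabla q\cdot v,
\qquad v\in C_c^\infty(\Omega)^d .
\end{equation}
For the lower bound, assume $\|\nabla p\|_{-1}<\infty$. By the Riesz theorem,
$\nabla p=\Div D$ in $\Omega$ for some $D$ with
$\|D\|_{L^2(\R^d)}=\|\nabla p\|_{-1}$. Extend $p$ by zero. It then suffices to sum
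the following local estimate over $R$.

\begin{lemma}\label{lem:q}
Let $\ell_0$ be a sufficiently large power of $2$, depending on $\Omega$. Let
$p:\R^d\to\R$ be measurable, with $p\in L^2_{loc}(\Omega)$ and $\nabla p=\Div D$ in
$\Omega$ for some $D\in L^2_{loc}(\R^d)^{d\times d}$. There is
$q\in C^\infty(\Omega)$ such that
\[
\int_{R\cap\Omega}|p-q|^2+\rho^2|\nabla q|^2\le C\int_{4R}|D|^2
\]
for every dyadic cube $R$ of side $\ell_0$. If $B$ and $p+\xi\cdot x$ are
$\ell_0\Z^d$-periodic, then so is $q+\xi\cdot x$.
\end{lemma}

\begin{proof}
Assume first $d\ge3$, and use Section \ref{sec:local} with $E=B$.

\emph{Choice of $\ell_0$ and $\delta$.} Let $Q$ be permeable, and let $\varphi$ be
a standard cut-off function equal to $1$ on $Q$ and supported in $2Q$. The function
$\varphi(1-U_Q)$ belongs to $H^1_0(\Omega)$. By \eqref{half}, its Rayleigh quotient
is at most $C\ell(Q)^{-2}$, so that $\ell(Q)\le CC_\Omega$. We take $\ell_0$ larger
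than this bound, and rescale so that $\ell_0=1$.

Let $P$ be a dyadic cube that is not permeable, and let $x\in3P\cap\Omega$. The
neighbors of the dyadic cube of side $4\ell(P)$ containing $x$ cover $5P$. By
subadditivity and Lemma \ref{lem:tree}(ii), one of them has
$\vartheta\ge c\delta_0$. We fix $\delta=\min(c\delta_0,2^{-d})$. Then
\begin{equation}\label{rhobound}
\rho\le4\ell(P)\ \text{ on }3P\cap\Omega\quad\text{whenever $P$ is not permeable.}
\end{equation}
In particular $\rho$ is bounded.

\emph{Construction of $q$.} Let $\mathcal D_k$ be the set of dyadic cubes of side
$2^{-k}$. Let $(\varphi_Q)_{Q\in\mathcal D_k}$ be a smooth nonnegative partition of
unity, made of translates of one function, with $\supp\varphi_Q\subset2Q$ and
$|\nabla\varphi_Q|\le C2^k$. For $k\ge1$, let $\chi_k$ be the sum of the
$\varphi_Q$ over the cubes $Q\in\mathcal D_k$ whose closure meets the closure of a
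non-permeable cube of $\mathcal D_{k-1}$. Then $\chi_k=1$ on each such
non-permeable cube, and in particular $\chi_1\equiv1$. By \eqref{rhobound},
$\rho\le8\cdot2^{-k}$ on $\Omega\cap\supp\chi_k$. Define
\[
m_k=\sum_{Q\in\mathcal D_k}m(Q)\varphi_Q,\qquad
\psi_k=\chi_k\prod_{j>k}(1-\chi_j),\qquad q=\sum_{k\ge1}\psi_km_k .
\]
Locally in $\Omega$ only finitely many $\chi_k$ are nonzero, so $q$ is smooth.
Telescoping gives $\sum_k\psi_k=1$ and
$\sum_k|\nabla\psi_k|\le2\sum_k|\nabla\chi_k|$. The statement on periodicity is
clear from the construction.

\emph{Estimate of $q$.} Let $x\in R\cap\Omega$ lie on the boundary of no dyadic
cube, and let $Q_k\in\mathcal D_k$ contain $x$. Let $k_0\ge1$ be the smallest index
such that $Q_k$ is permeable for all $k\ge k_0$. Let $k_1$ be the largest index
with $x\in\supp\chi_{k_1}$. Near $x$ we have $\chi_{k_0}=1$, so only the indices
$k_0\le k\le k_1$ contribute to $q$.

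For these indices $Q_k\in\mathcal C(x)$. By \eqref{median}, every neighbor $Q$ of
$Q_k$ satisfies $|m(Q)-m(Q_k)|\le\omega(Q_k)$, and hence
$|m(Q)-p(x)|\le\mathcal M_R(x)$. It follows that
\[
|m_k(x)-p(x)|\le\mathcal M_R(x),\qquad|\nabla m_k(x)|\le C2^k\mathcal M_R(x).
\]
Therefore $|q(x)-p(x)|\le\mathcal M_R(x)$, and
\[
|\nabla q(x)|=\Big|\sum_k\psi_k\nabla m_k+\big(m_k-p(x)\big)\nabla\psi_k\Big|
\le C2^{k_1}\mathcal M_R(x)\le C\,\frac{\mathcal M_R(x)}{\rho(x)} .
\]
Theorem \ref{thm:local} gives the required estimate.

\emph{The case $d=2$.} Put $\delta(2)=\delta(3)$. The cylinder $\Omega\times\R$
satisfies Assumption \ref{ass}, and by Lemma \ref{lem:tree}(iii) its function
$\rho$ is that of $\Omega$. Extend $p$ and $D$ independently of $x_3$, completing
the matrix $D$ by zeros. Apply the three-dimensional result, and average $q$ over
$x_3\in(0,\ell_0)$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

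\begin{proof}[Proof of Corollary \ref{cor:beta}]
For $p\in L^2_0(\Omega)$, the infimum defining $\nrm p$ may be restricted to
$q\in L^2_0(\Omega)$. Then
\[
\nrm p^2\ge\inf_q\big(\|p-q\|_{L^2}^2+\lambda\|q\|_{L^2}^2\big)
\ge\frac\lambda{1+\lambda}\|p\|_{L^2}^2 .
\]
Equality is approached when $p$ is almost optimal for $\lambda$ and
$q=p/(1+\lambda)$. Now apply Theorem \ref{thm:main}. The last assertion follows
from the closed range theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
Let $v\in H^1_0(\Omega)^d$ be divergence free. We first show that
\begin{equation}\label{orth}
\int_\Omega\nabla q\cdot v=0\quad\text{for all }q\in H^1_{loc}(\Omega)
\text{ with }\rho\nabla q\in L^2(\Omega).
\end{equation}
The truncations $q_n=\max(-n,\min(q,n))$ belong to $L^2(\Omega)$. By Lemma
\ref{lem:hardy}, the identity $\int\nabla q_n\cdot w=-\int q_n\Div w$ extends from
$C_c^\infty$ to $H^1_0$. Thus $\int\nabla q_n\cdot v=0$, and \eqref{orth} follows
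by dominated convergence.

Let $F\in H^{-1}(\Omega)^d$ vanish on the smooth, compactly supported, divergence
free fields. By de Rham's theorem, $F=\nabla p$ with $p\in L^2_{loc}(\Omega)$.
Theorem \ref{thm:main} provides $q$ with $p-q\in L^2$ and $\rho\nabla q\in L^2$. By
\eqref{parts}, density and \eqref{orth},
\[
\langle F,v\rangle=-\int_\Omega(p-q)\Div v+\int_\Omega\nabla q\cdot v=0 .
\]
The Hahn--Banach theorem gives the density statement.

Existence for \eqref{stokes} follows from the Lax--Milgram and de Rham theorems. By
the density just proved, every solution satisfies
$|u|_{H^1}^2=\langle f,u\rangle$. This gives uniqueness and the bound on $u$. The
norm equivalence follows from $\nabla p=f+\Delta u$ and Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:perm}]
The function $\rho$ is $\Z^d$-periodic. Indeed, integer translations preserve $B$
and the dyadic cubes of side at most $1$, and two larger dyadic cubes of equal side
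differ by such a translation. Apply Lemma \ref{lem:hardy} to $\varphi(x/L)v(x)$,
with $\varphi$ a cut-off function, and let $L\to\infty$. This gives
$\|v/\rho\|_{L^2(Y)}\le C\|\nabla v\|_{L^2(Y)}$ for $v\in X$. Identity
\eqref{orth} holds on the torus with the same proof. Hence, for divergence free
$v\in X$,
\[
\int_Y\xi\cdot v=\int_Y(\xi-\nabla q)\cdot v
\le C\|\rho(\xi-\nabla q)\|_{L^2(Y)}\|\nabla v\|_{L^2(Y)} ,
\]
which is the upper bound for $K$.

Let $w$ be the maximizer in \eqref{K}, so that $K\xi\cdot\xi=\int_Y|\nabla w|^2$.
By de Rham's theorem, $-\Delta w+\nabla\pi=\xi$ in $\Omega$ with a periodic
$\pi\in L^2_{loc}(\Omega)$, which we extend by zero. Apply Lemma \ref{lem:q} to
$p=\pi-\xi\cdot x$ and $D=\nabla w$, with $\ell_0\ge1$. The function
$\tilde q=q+\xi\cdot x$ is $\ell_0\Z^d$-periodic, and
$\int_{R\cap\Omega}\rho^2|\xi-\nabla\tilde q|^2\le C|R|\,K\xi\cdot\xi$. Averaging
the integer translates of $\tilde q$ gives the lower bound.
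\end{proof}

\section{The discrete problem}\label{sec:discrete}

We now prove Theorem \ref{thm:discrete}.

\subsection{Spectral equivalence}
We first compare $\rho$ with $\rho_V$. On a fluid voxel $V$,
\begin{equation}\label{rhoV}
\rho(x)\le\rho_V,\qquad\text{and}\qquad
\rho(x)\ge\rho_V/16\ \text{ if }\dist_\infty(x,B)\ge h/4 .
\end{equation}
Indeed, $\rho(x)=\rho_V$ unless $\rho(x)\le h/2$. In the latter case
$\dist_\infty(x,B)\le2\rho(x)\le h$, so a neighbor of the parent of $V$ contains a
solid voxel. By \eqref{rec} this neighbor has $\vartheta\ge2^{-d}\ge\delta$, whence
$\rho_V\le2h$. Since $\rho\ge\frac12\dist_\infty(\cdot,B)$, \eqref{rhoV} follows.

\emph{Lower bound.} Let $p$ be a discrete pressure. For
$v\in C_c^\infty(\Omega)^d$, let $\Pi v$ consist of the means of the normal
components of $v$ on the faces. It vanishes on the faces that are not open, and it
satisfies $p^T\mathsf B\Pi v=\int p\Div v$. The trace and Poincar\'e inequalities
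give $|\Pi v|_h\le C|v|_{H^1}$. By Theorem \ref{thm:main},
\[
\nrm p\le C\|\nabla p\|_{-1}\le C\sup_v\frac{p^T\mathsf Bv}{|v|_h}
=C\,(p^T\mathsf Sp)^{1/2}.
\]
Given $q\in H^1_{loc}(\Omega)$, let $q_V$ be its mean on $\frac12V$. Then
$h^d(p_V-q_V)^2\le2^d\int_V|p-q|^2$. For an open face $F=V|V'$, the convex hull
$T_F$ of $\frac12V\cup\frac12V'$ is at distance at least $h/4$ from $B$. By
\eqref{rhoV},
\[
h^{d-2}\rho_F^2(q_V-q_{V'})^2\le C\int_{T_F}\rho^2|\nabla q|^2 .
\]
Summing gives $\nrm p_h\le C\nrm p$.

\emph{Upper bound.} By summation by parts, as in \eqref{parts}, it suffices to
prove the discrete Hardy inequality
\begin{equation}\label{dhardy}
h^d\sum_{F\text{ open}}\rho_F^{-2}v_F^2\le C|v|_h^2 .
\end{equation}
Consider the faces of one orientation. Call a face \emph{near} if its center $x_F$
satisfies $\dist_\infty(x_F,B)\le2h$. A bounded number of shifts joins a near face
to a face of a solid voxel, where $v$ vanishes. Hence
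$h^{d-2}\sum_{\rm near}v_F^2\le C|v|_h^2$. Since $\rho_F\ge h$, this bounds the
contribution of the near faces.

Let $\tilde v$ be the continuous, piecewise multilinear function on the lattice of
face centers that equals $0$ at the near faces and $v_F$ at the others. Then
$\tilde v\in H^1_0(\Omega)$ and $|\tilde v|_{H^1}\le C|v|_h$. If $F$ is not near,
let $V$ be an adjacent voxel with $\rho_V=\rho_F$. Equivalence of norms in finite
dimension and \eqref{rhoV} give $h^d\rho_F^{-2}v_F^2\le C\int_V\tilde v^2/\rho^2$.
Lemma \ref{lem:hardy} now yields \eqref{dhardy}.

Finally, diagonalizing $\mathsf L$ shows that
$\nrm p_h^2=p^T(h^{-d}I+\mathsf L^+)^{-1}p$ for $p\perp\ker\mathsf L$. This proves
part (i).

\subsection{The solver}
The value of $\vartheta$ on a voxel depends only on which of its neighbors are
solid, so it can be read from a fixed finite table. One pass up the dyadic tree,
using \eqref{rec}, gives $\vartheta$ on the larger cubes. One pass down gives all
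the $\rho_V$. The unit cube is blocked, so no larger cube is needed. Thus
$\mathsf L$ is assembled in $O(N)$ operations.

We use the following theorem of Kyng and Sachdeva \cite{KS}. Let $\mathsf G$ be the
Laplacian of a connected weighted graph with $n$ vertices and $m$ edges. In
expected time $O(m\log^3n)$ one can compute a Cholesky factorization, with
$O(m\log^3n)$ nonzero entries, of a matrix $\mathsf Z$ that satisfies
$\frac12\mathsf G\le\mathsf Z\le\frac32\mathsf G$ with high probability.

The matrix $\mathsf A$ is obtained from such a Laplacian by deleting one vertex,
which represents all the faces that are not open. The same is true of the matrix
$\mathsf L_0$ obtained from $\mathsf L$ by fixing one pressure value in each
component. Moreover $\mathsf L^+$ is $\mathsf L_0^{-1}$, completed by zeros and
composed on both sides with the projection onto $(\ker\mathsf L)^\perp$. Both
graphs have $O(N)$ edges. By part (i), we therefore have a symmetric positive
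definite operator that is spectrally equivalent to
$\operatorname{diag}(\mathsf A^{-1},\mathsf S^{-1})$ and can be applied in
$O(N\log^3N)$ operations. Here pressures are taken in $(\ker\mathsf L)^\perp$.

With this preconditioner, the spectrum of the symmetric form of \eqref{mac} lies in
$[-C,-c]\cup[c,C]$ \cite{SW,MW}. The minimal residual method then reduces the error
by the factor $\epsilon$, in the norm $(|v|_h^2+p^T\mathsf Sp)^{1/2}$, within
$C\log(1/\epsilon)$ iterations. Starting from zero and using part (i) once more
gives part (ii). \qed

\end{document}
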